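\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cpct}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ft}{\tilde f}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[ ]{Widom's Formula for the Norms of Extremal Polynomials on Arbitrary Compact Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Widom expressed the minimal norm of a monic polynomial of degree $n$ on a system of smooth Jordan curves in terms of an extremal problem for analytic functions in the complement. We determine how accurate this description is for an arbitrary compact set in the plane. The two minima always agree up to a factor $C\sqrt{\log n\log\log n}$, where $C$ is an absolute constant. The exponent $1/2$ is sharp: there is a regular compact set for which the ratio is $(\log n)^{1/2-o(1)}$ along a subsequence. It follows that the norms of Chebyshev polynomials are conformal invariants of the complement up to a factor $(\log n)^{1/2+o(1)}$, and up to no smaller power of $\log n$.
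\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Background}

Let $K\subseteq\bbC$ be an infinite compact set. Given a probability measure $\mu$ on $K$ and $1\leq q<\infty$, let $P_n(z;\mu,q)$ be a monic polynomial of degree $n$ with the least possible norm in $L^q(\mu)$. We write $t_n(K)$ for the least possible supremum norm on $K$, which is attained by the \textit{Chebyshev polynomial}. The two problems are linked by the identity
\begin{equation}\label{minimax}
t_n(K)=\max_{\mu}\|P_n(\mu,q)\|_{L^q(\mu)},
\end{equation}
so $t_n(K)$ is the norm of the largest $L^q$-extremal polynomial that $K$ can carry.

When $K$ is a closed Jordan region with analytic boundary, such norms are found by comparing polynomials with powers of the exterior conformal map. This was done by Geronimus \cite{Geronimus} for measures on the boundary and by Simanek \cite{Simanek} for measures spread over the region. Widom \cite{Widom} found the object that replaces these powers on a general set. Let $\Omega$ be the unbounded component of $\bbC\setminus K$. Put $\|f\|_{\partial\Omega}=\limsup_{z\to\partial\Omega}|f(z)|$ and
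\[
m_n(K)=\inf\left\{\|f\|_{\partial\Omega}: f\mbox{ holomorphic in }\Omega,\ f(z)=z^n+O(z^{n-1})\mbox{ at }\infty\right\}.
\]
Then $\cpct(K)^n\leq m_n(K)\leq t_n(K)$, where $\cpct$ is logarithmic capacity. If $K$ is regular for the Dirichlet problem, then $m_n(K)=\cpct(K)^n\|F_n\|_\infty$, where $F_n$ is the character-automorphic \textit{Widom minimizer} (see \cite{Review}). Unlike $t_n(K)$, the number $m_n(K)$ depends only on the conformal structure of $\Omega$.

\begin{theorem}[\cite{Widom}]\label{widom}
If $K$ is a finite union of disjoint closed Jordan regions with $C^{2+}$ boundaries, then $t_n(K)/m_n(K)\to1$.
\end{theorem}

Much of the later work on Chebyshev polynomials asks how far this principle extends. The ratio tends to $2$ for finite unions of real intervals \cite{Widom}, and more generally for real Parreau--Widom sets on which the direct Cauchy theorem holds \cite{CSYZ}. Its limit for an analytic arc was recently found in \cite{BERW}. Andrievskii \cite{And1,And2} proved that it is bounded for finite unions of quasidisks and quasiconformal arcs, and is $O(\log n)$ for finite unions of continua. In all of these cases $m_n(K)/\cpct(K)^n$ is bounded. For general sets, $t_n(K)/\cpct(K)^n$ can grow at any subexponential rate \cite{GH}, and for regular real sets it is bounded only in the Parreau--Widom case \cite{AZ}. We refer to \cite{Review,Rubin} for surveys.

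We know of no earlier upper bound for $t_n/m_n$ that is valid for all compact sets, and of no example where this ratio is unbounded. Our main results provide both.

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that for every infinite compact set $K\subseteq\bbC$ and every $n\geq3$,
\[
m_n(K)\leq t_n(K)\leq C\sqrt{\log n\,\log\log n}\;m_n(K).
\]
\end{theorem}

\begin{theorem}\label{lower}
\begin{enumerate}
\item[(a)] For every $\eps>0$ and all sufficiently large $n$, there is a finite union $K$ of disjoint closed Jordan regions with analytic boundaries such that $m_n(K)=\cpct(K)^n$ and $t_n(K)\geq(\log n)^{1/2-\eps}m_n(K)$.
\item[(b)] There is a regular compact set $K$ such that
\[
\limsup_{n\to\infty}\frac{\log\left(t_n(K)/m_n(K)\right)}{\log\log n}=\frac12.
\]
\end{enumerate}
\end{theorem}

Together, these theorems say that
\[
\sup_K\frac{t_n(K)}{m_n(K)}=(\log n)^{1/2+o(1)}.
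\]
Thus Widom's formula holds on every compact set up to a small universal factor, but it can fail even as a statement about orders of magnitude. We do not determine the factor $(\log n)^{o(1)}$. By (\ref{minimax}), both theorems also describe the largest $L^q$-extremal polynomials on $K$. They have the following further consequence.

\begin{corollary}\label{conformal}
Suppose there is a conformal map of $\Omega_1$ onto $\Omega_2$ of the form $z+O(1)$ at $\infty$. Then $t_n(K_1)\leq C\sqrt{\log n\log\log n}\;t_n(K_2)$ for $n\geq3$. The factor cannot be replaced by $C(\log n)^{1/2-\eps}$, even when $K_2$ is a polynomial lemniscate.
\end{corollary}

\noindent\textbf{Example.} On every compact set, $\log t_n=\log m_n+O(\log\log n)$. So if $t_n/\cpct^n$ grows like a power of $n$, or faster, then its growth exponent is determined by Widom's problem and is a conformal invariant.

\vspace{2mm}

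\noindent\textbf{Example.} Let $K$ be regular, and suppose the sum $PW(K)$ of the critical values of its Green function is finite. Then $m_n\leq e^{PW(K)}\cpct(K)^n$ by \cite{Wid71}, so $t_n/\cpct(K)^n=O(\sqrt{\log n\log\log n})$. We do not claim that this is optimal for such sets.

\subsection{Tools and Methods}\label{tools}

We write $dA$ for area measure and $B(z,r)$ for an open disk. The letters $C$ and $c$ denote positive constants, which are absolute outside Section \ref{example}.

If $P$ is a polynomial with leading term $\gamma z^n$, the Hahn--Banach theorem gives
\begin{equation}\label{dual}
|\gamma|\,t_n(K)=\max_\nu\left|\int P\,d\nu\right|,
\end{equation}
where $\nu$ runs over complex measures on $K$ of total variation $1$ that annihilate the polynomials of degree less than $n$. Taking $\mu=|\nu|$ for an extremal $\nu$ proves (\ref{minimax}).

The \textit{Green potential} of a measure $\sigma\geq0$ in a Jordan domain $U$ is $\int g_U(\cdot,\xi)\,d\sigma(\xi)$. If $h$ is smooth and subharmonic in $U$ and $0\leq h\leq M$, then the Green potential of $\Delta h\,dA$ is at most $2\pi M$. If a measure $\sigma$ on the unit disk $\bbD$ has Green potential at most $M$, then $\log(1/|w|)\,d\sigma$ is a Carleson measure of norm at most $CM$. We may therefore state the theorems of Carleson and Wolff as follows (see Chapters II and VIII of \cite{Garnett}).

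\begin{theorem}\label{wolff}
\begin{enumerate}
\item[(i)] If $\sigma$ has Green potential at most $M$ in $\bbD$, then $\int|F|(1-|w|^2)\,d\sigma\leq CM\|F\|_{H^1}$ for all $F\in H^1$.
\item[(ii)] Let $\psi$ be $C^1$ with compact support in $\bbD$. Suppose the Green potentials of $|\psi|^2dA$ and $|\partial\psi|\,dA$ are at most $M^2$ and $M$, respectively. Then there is a continuous $b$ on $\overline\bbD$ with $\dbar b=\psi$ in $\bbD$ and $|b|\leq CM$ on $\partial\bbD$. In particular, $|\int F\psi\,dA|\leq CM\|F\|_{H^1}$ for all $F\in H^1$.
\end{enumerate}
\end{theorem}

We will also use the Koebe distortion theorems and Hardy's inequality $\int_{\bbD}\psi^2(1-|w|^2)^{-2}dA\leq C\int_\bbD|\nabla\psi|^2dA$ for $\psi$ vanishing on $\partial\bbD$.

The exponent $1/2$ has the same origin as in Makarov's law of the iterated logarithm \cite{Makarov}. The logarithm of the derivative of a conformal map behaves like a random walk, polynomials of degree $n$ resolve about $\log n$ of its steps, and in that time the walk moves a distance of about $\sqrt{\log n}$.

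In Section \ref{first} we apply Wolff's method from the corona theorem to the sublevel sets of $f$ and obtain Theorem \ref{upper} with the factor $\log n$. In Section \ref{sharp} we improve this to the stated bound. Section \ref{example} contains the main construction. It composes randomly rotated conformal maps of increasing frequency, as in the conformal snowflakes of Beliaev and Smirnov \cite{BS}, but each map is chosen according to the outcome of the earlier ones. In Section \ref{conseq} we deduce Theorem \ref{lower} and Corollary \ref{conformal}.

\section{A Logarithmic Bound}\label{first}

In this section and the next, $n\geq3$ and $L=\log n$. We fix $f$ holomorphic in $\Omega$ with $f(z)=\gamma z^n+O(z^{n-1})$, $\gamma\neq0$, and $\|f\|_{\partial\Omega}<1$. Theorem \ref{upper} amounts to the estimate $|\gamma|t_n(K)\leq C\sqrt{L\log L}$.

Let $u=\log^+|f|$ in $\Omega$ and $u=0$ elsewhere. This function is continuous and subharmonic in $\bbC$, and harmonic where it is positive. The compact set $K_0=\{u=0\}$ contains $K$. If $t>0$ is a regular value of $u$, the maximum principle shows that $\{u<t\}$ is a finite union of Jordan domains with analytic boundaries. The flux of $u$ through $\{u=t\}$ is $2\pi n$, so
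\begin{equation}\label{energy}
\int_{\{a<u<b\}}|\nabla u|^2dA=2\pi n(b-a),\qquad 0\leq a<b.
\end{equation}
The same statements hold for $\log^+|P|$ when $P$ is a polynomial of degree $n$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Put $\ft=\chi(u)f$ and $\Sigma=\{1/2\leq u\leq1\}$. Since $|f'|=|f||\nabla u|$ where $u>0$, we have in any conformal coordinate
\begin{equation}\label{fderiv}
|\dbar\ft|\leq C|\nabla u|1_\Sigma,\qquad|\Delta\ft|\leq C|\nabla u|^21_\Sigma.
\end{equation}

\begin{lemma}\label{local}
Let $U$ be a Jordan domain with analytic boundary such that $u\leq s$ in $U$ and $u>1$ on $\partial U$. Then the Green potential in $U$ of $|\nabla u|^21_\Sigma\,dA$ is at most $Cs$. Moreover, there is a function $\Phi$ holomorphic in $U$ with $|\Phi-\ft|\leq Cs$ in $U$.
\end{lemma}

\begin{proof}
Choose a smooth convex $h$ with $h=0$ on $(-\infty,1/4]$, $h''=1$ on $[1/2,1]$, and $h(t)\leq Ct$. Then $0\leq h(u)\leq Cs$ and $\Delta h(u)\geq|\nabla u|^21_\Sigma$, which proves the first claim.

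Now map $U$ to $\bbD$. By (\ref{fderiv}) and Theorem \ref{wolff}(ii), there is $b$ with $\dbar b=\dbar\ft$ and $|b|\leq Cs$ on the boundary. Since $\Delta b=\Delta\ft$, the first claim and (\ref{fderiv}) give $|b|\leq Cs$ in the interior as well. Take $\Phi=\ft-b$.
\end{proof}

The next lemma says that a sublevel set is visible from a given point at only about $\log n$ scales.

\begin{lemma}\label{logarea}
Let $v$ be $u$, or $\log^+|P|$ for a polynomial $P$ of degree $n$. Let $t>1$ and $A\geq2$. Suppose $v\leq t-1$ on $B(\xi,r)$ and $v\geq t$ somewhere on $\overline{B(\xi,Ar)}$. Then
\[
\int_{\{v\leq t\}\setminus B(\xi,r)}\frac{dA(z)}{|z-\xi|^2}\leq C\log(An).
\]
\end{lemma}

\begin{proof}
Let $V=(v-t+1)_+$ and $M(\tau)=\max_{|z-\xi|=e^\tau}V$. The function $M$ is convex, so $M(\log(A^2r))\geq2$. For $j\geq1$ define $\tau_j$ by $M(\tau_j)=2^j$. Let $a_j$ be the measure of the set of $\tau\in[\tau_j,\tau_{j+1}]$ for which the circle $|z-\xi|=e^\tau$ meets $\{V\leq1\}$. The integral in question is at most $2\pi(2\log A+\sum_j a_j)$.

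On each such circle, $\min(V,2^j)$ oscillates by at least $2^{j-1}$. By the Cauchy--Schwarz inequality and (\ref{energy}),
\[
c\,4^ja_j\leq\int|\nabla\min(V,2^j)|^2dA=2\pi n2^j.
\]
Also, the Caccioppoli inequality for the nonnegative subharmonic function $V$ bounds its Dirichlet integral over $B(\xi,e^{\tau_{j+1}-1})$ by $C4^j$. The same argument then gives $a_j\leq1+C$. Thus $a_j\leq C\min(1,n2^{-j})$, and we sum over $j$.
\end{proof}

\begin{proposition}\label{crude}
There is a polynomial $P$ with leading term $\gamma z^n$ such that $|P-\ft|\leq CL+\frac12|\ft|$ throughout $\bbC$. In particular, $|\gamma|t_n(K)\leq CL$.
\end{proposition}

\begin{proof}
Let $T\in[L+C_0,L+C_0+1]$ be a regular value of $u$, where $C_0$ is a large absolute constant. Lemma \ref{local} gives $\Phi$ holomorphic on $\{u<T\}$ with $|\Phi-\ft|\leq CT$. On $\{T-2\leq u<T\}$ we can write $\Phi=fe^{\eta}$ with $|\eta|\leq CTe^{-T}$. Define
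\[
\Phi_1=\begin{cases}\Phi,&u\leq T-2,\\ f\exp\big((1-\chi(u-T+2))\eta\big),&T-2\leq u\leq T-1,\\ f,&u\geq T-1.\end{cases}
\]
Then $\dbar\Phi_1=\psi\Phi_1$, where $\psi$ is supported in $\{T-2\leq u\leq T-1\}$ and $|\psi|\leq CTe^{-T}|\nabla u|$. Put
\[
h(z)=\frac1\pi\int\frac{\psi(\zeta)}{z-\zeta}\,dA(\zeta),\qquad P=\Phi_1e^{-h}.
\]
The function $P$ is entire and $P/f\to1$ at $\infty$, so $P$ is a polynomial with leading term $\gamma z^n$.

Suppose $u(z)\leq T-4$, and let $d=\dist(z,\{u\geq T\})$. On $B(z,d)$ we have $|\Phi|\leq2e^T$, so the Schwarz lemma shows that $u\leq T-3$ on $B(z,cd)$. By the Cauchy--Schwarz inequality, (\ref{energy}), and Lemma \ref{logarea},
\[
|h(z)|\leq CTe^{-T}\sqrt{nL}\leq1/10
\]
if $C_0$ is large. Hence $|P-\ft|\leq CT+\frac14|\ft|$ on $\{u\leq T-4\}$. In particular $|P/f-1|\leq1/2$ on $\{u=T-4\}$, and the maximum principle extends this bound to $\{u\geq T-4\}$.
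\end{proof}

The loss in Proposition \ref{crude} is the height of the sublevel set that we used. In the next section we show that a height of about $\sqrt L$ is enough.

\section{The Upper Bound}\label{sharp}

By Proposition \ref{crude} we may assume that $n$ is large. Let $P$ be the polynomial constructed there and let $v=\log|P|$. Then $|P|\leq CL$ on $\{u\leq1\}$, and $|u-v|\leq2$ wherever $u$ or $v$ exceeds $2\log L$.

Fix a measure $\nu$ on $K_0$ as in (\ref{dual}). We must show that $|\int P\,d\nu|\leq C\sqrt{L\log L}$. Define
\[
\alpha(z)=\int\frac{d\nu(\xi)}{z-\xi},\qquad\Xi(z)=\int\frac{P(\xi)\,d\nu(\xi)}{z-\xi}.
\]
Then $\alpha=O(z^{-n-1})$ at $\infty$. Since $(P(z)-P(\xi))/(z-\xi)$ has degree $n-1$ in $\xi$, we have $\Xi=P\alpha$ off $K_0$. Put $s_0=3\sqrt{L\log L}$, and note that $e^{s_0}$ is larger than any fixed power of $L$.

\begin{lemma}\label{level}
There is a regular value $s\in(s_0,s_0+1)$ of $v$ such that $G=\{v<s\}$ satisfies $\int_{\partial G}|\alpha||dz|\leq CL$. Moreover, if $\xi\in K_0$ and $d=\dist(\xi,\partial G)$, then
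\begin{equation}\label{marc}
\int_{G\setminus B(\xi,d/2)}\frac{dA(z)}{|z-\xi|^2}\leq CL.
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in K_0$ let $d_1=\dist(\xi,\{v\geq s_0+1\})$. By the Schwarz lemma, $v<s_0$ on $B(\xi,cd_1)$. Lemma \ref{logarea} bounds the integral of $|z-\xi|^{-2}$ over $\{v\leq s_0+1\}\setminus B(\xi,cd_1)$ by $CL$. Since $d\geq cd_1$, this proves (\ref{marc}) for every $s$. It also shows that the integrals of $|\alpha'|$ and $|\Xi'|$ over $\{s_0<v<s_0+1\}$ are at most $CL$ and $CL^2$. Now
\[
|\alpha||\nabla v|=|\alpha P'/P|\leq|\alpha'|+e^{-v}|\Xi'|,
\]
and the coarea formula provides $s$.
\end{proof}

Each component $U$ of $G$ satisfies the hypotheses of Lemma \ref{local}, with $s+2$ in place of $s$. Given a conformal map $w:U\to\bbD$, let $\lambda=|w'|/(1-|w|^2)$. Let $\rho$ be the pseudo-hyperbolic distance in $U$, and put $\rho=1$ for points in different components. Define
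\[
E=\{v\leq s-1\},\qquad E_1=\{v\leq s-2\}.
\]
By the Schwarz--Pick lemma for $e^{-s}P$, we have $\rho\geq c$ between $E_1$ and $G\setminus E$, and also between $K_0$ and $\partial E_1$.

Hardy's inequality for $\min(1,s-v)$ and (\ref{energy}) give $\int_E\lambda^2dA\leq Cn$. Splitting the next integral according to whether $1-\rho^2\geq1/n$, we obtain
\begin{equation}\label{hyp}
\int_E\frac{1-\rho(z,\xi)^2}{\rho(z,\xi)}\,\lambda(z)^2dA(z)\leq CL,\qquad\xi\in G.
\end{equation}
In particular, the Green potential of $1_E\lambda^2dA$ is at most $CL$.

We now remove the singularities of $\alpha$ and $\Xi$. For $\xi\in K_0\cap U$, choose $w$ with $w(\xi)=0$. Put $k_\xi=w'/w$ on $U$ and $k_\xi=0$ on the other components. Then $|k_\xi|=\lambda(1-\rho^2)/\rho$, and $k_\xi\,dz/2\pi i$ is harmonic measure at $\xi$ on $\partial U$. The function $h_\xi(z)=(z-\xi)^{-1}-k_\xi(z)$ is holomorphic on $\overline G$, and so are
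\[
\alpha_0=\int h_\xi\,d\nu(\xi),\qquad\Xi_0=\int h_\xi P(\xi)\,d\nu(\xi).
\]

\begin{lemma}\label{majorant}
On each component of $G$ where $\alpha_0\not\equiv0$, there is a holomorphic function $H$ with positive real part such that $O=H^2w'$ has the following properties. The norms of the functions $H^2\circ w^{-1}$ in $H^1$ have sum at most $C$, and
\begin{gather}
|O'/O|\leq C\lambda,\qquad|\alpha_0|\leq L|O|,\qquad\lambda\int(1-\rho(\cdot,\xi)^2)\,d|\nu|(\xi)\leq|O|,\label{oprop}\\
|\Xi_0'|\leq CL^2\lambda|O|\quad\mbox{on }E_1.\label{xiprop}
\end{gather}
\end{lemma}

\begin{proof}
Let $d=\dist(\xi,\partial G)$. The Koebe theorems and Cauchy's estimate give $|h_\xi'|\leq Cd^{-2}$ on $B(\xi,d/2)$, and $|k_\xi'|\leq C\lambda|k_\xi|$ off this disk. By (\ref{marc}) and (\ref{hyp}), we get $\int_E|h_\xi'|\,dA\leq CL$. Hence the measure
\[
\nu^*=|\nu|+L^{-2}|\Xi_0'|1_E\,dA
\]
has total mass at most $C$. Define
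\[
\alpha^*=\lambda\int(1-\rho(\cdot,\xi)^2)\,d\nu^*(\xi)+\frac{|\alpha_0|}{L}.
\]
The sub-mean value inequality on the disks $B(z,c/\lambda(z))\subseteq E$ shows that $|\Xi_0'|\leq CL^2\lambda\alpha^*$ on $E_1$.

In the coordinate $w$, the function $a^*=\alpha^*/|w'|$ is
\[
\int_U\frac{1-|w(\xi)|^2}{|1-\overline{w(\xi)}w|^2}\,d\nu^*(\xi)+\frac{|\alpha_0/w'|}{L}.
\]
So $a^*$ is logarithmically subharmonic. By Lemma \ref{level}, its integrals over the unit circle have sum at most $C$. Let $\Real H$ be the Poisson integral of $\sqrt{a^*}$, with $H$ real at $w=0$. Then $|H|^2\geq a^*$, so $|O|\geq\alpha^*$. Also $\|H\|_{H^2}^2\leq2\|a^*\|_{L^1}$. Finally, $|H'/H|\leq C\lambda$ because $\Real H>0$, and $|w''/w'|\leq C\lambda$ by Koebe's theorem.
\end{proof}

We discard the components on which $\alpha_0\equiv0$, and on the others we put $B=\alpha_0/O$ and $Z=\Xi_0/O$. So far we know only that $|B|\leq L$. The following lemma is the key step.

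\begin{lemma}\label{key}
There is an absolute constant $C_1$ such that $|B|\leq C_1$ at all points of $E_1$ where $|Z|\leq e^{s/2}$.
\end{lemma}

\begin{proof}
By (\ref{oprop}) and (\ref{xiprop}), $|Z'|\leq C\lambda(L^2+|Z|)$ on $E_1$. Let $\phi(t)=(t-s/2)_+^2/L$. Since $e^{s/2}\geq L^2$, it follows that
\[
\Delta\phi(\log|Z|)\leq C\lambda^2/L\quad\mbox{in }E_1.
\]
Let $V$ be the Green potential of $CL^{-1}1_E\lambda^2dA$. Then $0\leq V\leq C$ by (\ref{hyp}), and
\[
S=\log|B|-\phi(\log|Z|)-V
\]
is subharmonic in the interior of $E_1$.

On $\partial E_1$, (\ref{oprop}) gives $|\alpha-\alpha_0|\leq C|O|$ and $|\Xi-\Xi_0|\leq CL|O|$. So at each point of $\partial E_1$, either $|B|\leq C$ or $|\alpha|\geq|O|$. In the second case $|\Xi|=e^{s-2}|\alpha|\geq e^{s-2}|O|$. Then $|Z|\geq e^{s-3}$, and
\[
\phi(\log|Z|)\geq(s/2-3)^2/L\geq\log L\geq\log|B|.
\]
In both cases $S\leq C$. Therefore $S\leq C$ on $E_1$, and the lemma follows.
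\end{proof}

\noindent\textit{Proof of Theorem \ref{upper}.}
Since $(P-f)\alpha=O(z^{-2})$, we have
\[
\int P\,d\nu=\frac1{2\pi i}\int_{\partial G}f\alpha\,dz
=\int\left(\frac1{2\pi i}\int_{\partial G}fk_\xi\,dz\right)d\nu(\xi)+\frac1\pi\int_\Sigma\alpha_0\,\dbar\ft\,dA.
\]
The integral in parentheses is the Poisson integral of $f$ at $\xi$. By Lemma \ref{local} it equals $\Phi(\xi)+O(s)$, which is $O(s)$ because $\ft(\xi)=0$.

To estimate the last integral, fix a smooth, compactly supported $\theta:\bbC\to\bbC$ that is the identity on $\{|\zeta|\leq C_1\}$. Write $\alpha_0=O\theta(B)+O(B-\theta(B))$.

In the coordinate $w$, the contribution of $O\theta(B)$ is $\int H^2\psi\,dA$, where $\psi=\theta(B)\dbar\ft$. We have $|\psi|^2\leq C|\nabla u|^21_\Sigma$ and
\[
|\partial\psi|\leq C|\nabla u|^21_\Sigma+C\frac{|B'|^2}{(1+|B|^2)^2}.
\]
The last term is a multiple of $\Delta\log(1+|B|^2)$, so its Green potential is at most $C\log L\leq Cs$. By Lemma \ref{local} and Theorem \ref{wolff}(ii), the total contribution of $O\theta(B)$ is at most $Cs$.

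The remaining term vanishes off $\Sigma'=\Sigma\cap\{|B|>C_1\}$. Let $\mathcal K=\int|k_\xi|\,d|\nu|(\xi)$. On $\Sigma'$ we have $|P|\leq CL$, so Lemma \ref{key} gives
\[
e^{s/2}|O|\leq|\Xi_0|\leq|P\alpha|+CL\mathcal K\leq CL^2|O|+CL\mathcal K.
\]
Thus $|O|\leq CLe^{-s/2}\mathcal K$ on $\Sigma'$, and (\ref{hyp}) yields $\int_{\Sigma'}|O|\lambda\,dA\leq CL^2e^{-s/2}$. By Lemma \ref{local} and Theorem \ref{wolff}(i), $\int_\Sigma|O||\nabla u|^2\lambda^{-1}dA\leq Cs$. Hence the remaining term contributes at most
\[
CL\int_{\Sigma'}|O||\nabla u|\,dA\leq CL^2\sqrt s\,e^{-s/4}\leq1.
\]
We conclude that $|\int P\,d\nu|\leq Cs\leq C\sqrt{L\log L}$. \hfill$\Box$

\vspace{2mm}

In the next section we show that the fluctuations allowed for in Lemma \ref{key} really occur.

\section{Sets with Large Chebyshev Polynomials}\label{example}

Fix $\eta\in(0,1/10)$ and an integer $m\geq4/\eta$. In this section constants may depend on $\eta$. Our goal is the following result.

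\begin{proposition}\label{bad}
Let $k$ be a sufficiently large integer and let $n\geq\exp(k^{2+4\eta})$. There exist
\begin{enumerate}
\item a finite union $K\subseteq\overline{B(0,3)}$ of disjoint closed Jordan regions, containing a closed disk of radius $1/n$, and
\item a rational function $f$ with $f(z)=\gamma z^n+O(z^{n-1})$ at $\infty$, whose finite poles lie in the interior of $K$,
\end{enumerate}
such that $|f|<1$ on $\partial K$ and $|\gamma|t_n(K)\geq ck$.
\end{proposition}

The idea is to start with a charge of total mass $k$ on the unit circle and to perturb the circle at finer and finer scales. Whenever the field of the charge nearly vanishes on a small interior disk, we move some charge into that disk. After about $k^2$ steps, almost no charge remains on the curve. The set $K$ will consist of these disks and a ring of tiny components along the final curve.

Choose $\eps_0>0$ so that $\eps_0\max_{|\zeta|\leq e}|1-(1-2\zeta)^m|\leq10^{-4}$. Put
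\[
\eps=\eps_0/100,\quad\delta=k^{-\eta},\quad\kappa=c_1\delta,\quad\ell=k^M,\quad N_t=\ell^t,\quad T=3\lceil k^{2+3\eta}\rceil.
\]
Here $c_1=c_1(\eta)$ is small and $M$ is a large even absolute constant. We call a quantity \textit{negligible} if it is $O(k^{-50})$.

For $t\leq T$ we will construct three objects:
\begin{itemize}
\item a conformal map $\Psi_t$ on $\{|w|\leq e^{1/N_t}\}$ with $\Psi_t(0)=0$ and $\Psi_t'(0)=1$;
\item a polynomial $\Xi_t$ in $1/z$ with $\Xi_t(z)=k/z+O(z^{-2})$;
\item a rational function $R_t$.
\end{itemize}
We put
\[
X_t(w)=w\Psi_t'(w)\,\Xi_t(\Psi_t(w)),\qquad Y_t=X_t-R_t.
\]
One should think of $R_t$ as the density of the remaining charge, and of $X_t$ and $Y_t$ as the fields just outside and just inside the curve. We start with $\Psi_0(w)=w$, $\Xi_0(z)=k/z$, and $R_0=k$.

At step $t$, write $N=N_t$, $D=N/\sqrt\ell$, and $\zeta=\beta_tw^N$. The numbers $\beta_t$ are independent and uniformly distributed on the unit circle. For $|w|=1$, write $x=X_{t-1}(w)$, $R=R_{t-1}(w)$, and $r=\Real R$. Let $\langle y\rangle=\min(1,\max(0,y))$. Each step is specified by an entire function $s(\zeta)$ and three functions $a,b,p$ on the circle. We cycle through the following three types, in order.

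\vspace{1mm}
\noindent\textit{Type I.} Pick a new independent number $\vartheta$, uniformly in $[\eps_0,2\eps_0]$. Put $\sigma=\min\{r-2,\ k^{20}(\vartheta-|x/R-1|)\}$ and
\[
s=1-(1-2\zeta)^m,\qquad a=\langle\sigma+1\rangle(R/x-1),\qquad b=0,\qquad p=\langle\sigma\rangle.
\]
Here $a=p=0$ if $r\leq1$ or $\sigma\leq-1$.

\noindent\textit{Type II.} $s=e^{\eps\zeta}-1$, \ $a=1$, \ $b=-\frac12\kappa\eps\langle r-2\rangle\langle k^{-10}|x|\rangle$, \ $p=0$.

\noindent\textit{Type III.} $s=0$, \ $a=0$, \ $b=\kappa\langle r-2\rangle\langle2-k^{-11}|x|\rangle$, \ $p=0$.
\vspace{1mm}

Let $A$ and $B$ be the Fej\'er means of order $D$ of $a$ and $b$, regarded as Laurent polynomials in $w$. Let $w_1,\ldots,w_N$ be the solutions of $\zeta=1/2$, and put $p_j=p(w_j/|w_j|)$. If $p_j>0$, we call the closed disk $|w-w_j|\leq\delta/N$ a \textit{pocket}. Define
\[
H(w)=\frac{A(w)}N\int_0^\zeta s(y)\frac{dy}y,\qquad\Pi(w)=\frac\delta N\sum_{j=1}^Np_j\frac{(1-|w_j|^2)w}{(w-w_j)(1-\overline{w_j}w)}.
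\]
Let $J=\eps N^{-1}wB'(w)$ in a step of Type II, and $J=0$ otherwise. Let $J_-$ be the part of $J$ with nonpositive powers of $w$. Finally, put $\varphi(w)=we^{H(w)}$ and
\begin{gather*}
\Psi_t=\Psi_{t-1}\circ\varphi,\qquad R_t=R_{t-1}+B(\zeta+1/\zeta)+J_--\Pi,\\
\Xi_t(z)=\Xi_{t-1}(z)+\frac1{2\pi i}\oint\frac{B(w)/\zeta}{z-\Psi_{t-1}(w)}\,\frac{dw}w,
\end{gather*}
where the integral is over a small circle about $0$.

The last integral is a polynomial in $1/z$ that is $O(z^{-2})$, and $X_t$ has a pole of order at most $2N_t$ at $0$. In Type I we have $|a|\leq3\eps_0$. So in all cases, Bernstein's inequality and the choice of $\eps_0$ give
\begin{equation}\label{small}
|NH|\leq1/100,\qquad|wH'|\leq1/100\qquad\mbox{for }|w|\leq e^{1/N}.
\end{equation}
Thus $\varphi$ is starlike, hence univalent, on this disk. So $\Psi_t$ is conformal there, and $2^{-t}\leq|\Psi_t'|\leq2^t$.

\begin{lemma}\label{step}
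The following hold for every outcome and every $t\leq T$.
\begin{enumerate}
\item[(a)] If $|w|=1$ and $|w'-w|\leq1/(2N_t)$, then $|X_t(w')|+1\leq C(|X_t(w)|+1)\leq C^{t+1}k$ and $|R_t(w')|\leq k^3$.
\item[(b)] Let $\mathcal P$ be the Poisson kernel at the point $1/2$. On the unit circle,
\[
R_t=R+2b\Real\zeta-\delta p\,\mathcal P(\zeta)+O(k^{-50}).
\]
Up to an error $O(k^{-50})(1+|x|)$, the value of $X_t$ in the three types of step is, respectively,
\[
x(1+as(\zeta)),\qquad xe^{\eps\zeta}(1+O(k^{-10})),\qquad x+b\bar\zeta.
\]
\item[(c)] $Y_t(0)=0$, and the poles of $Y_t$ in $\overline\bbD$ are the centers of the pockets created so far. On the boundaries of these pockets, $|Y_t|\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $t$. By (a) at time $t-1$ and Cauchy's estimate, at points within $3/N$ of a point $w$ of the circle we have
\begin{equation}\label{slow}
X_{t-1}=x+O(\ell^{-1})(1+|x|),\qquad R_{t-1}=R+O(k^3\ell^{-1}).
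\end{equation}
In the same way, $a,b,p$ are Lipschitz with constant $k^{C_0}N_{t-1}$, where $C_0$ is absolute. Note that $\log D\leq k^4$. So if $M$ is large, then $A-a(w)$, $B-b(w)$, $A'/N$, $B'/N$, and $J_-$ are all negligible within $3/N$ of $w$.

In the integral defining $\Xi_t$, move the contour out to $|w|=e^{1/(2N_{t-1})}$. On this circle $|B/\zeta|\leq e^{-\ell/4}$. Collecting the residue and applying the Koebe one-quarter theorem, we get
\[
w\Psi_{t-1}'\,\Xi_t(\Psi_{t-1})=X_{t-1}+B/\zeta+\mathcal E,
\]
where $\mathcal E$ is holomorphic on $|w|\leq e^{2/N}$, vanishes at $0$, and is $O(Ne^{-\ell/4})$. Write $\varphi^*F=(F\circ\varphi)(1+wH')$. Then
\begin{equation}\label{xrec}
X_t=\varphi^*(X_{t-1}+B/\zeta+\mathcal E).
\end{equation}

By (\ref{small}), (\ref{slow}), and (\ref{xrec}), the quantity $|X_t(w')|+1$ is comparable to $|x|+1$ whenever $|w'-w|\leq1/(2N)$, with constants that do not depend on $t$. At such points, $|R_t-R_{t-1}|\leq C$. This proves (a). The formulas for $X_t$ in (b) follow from (\ref{slow}) and (\ref{xrec}). On the circle, $\Pi$ is $\delta N^{-1}\sum_jp_j\mathcal P_j$, where $\mathcal P_j$ is the Poisson kernel at $w_j$, and $N^{-1}\sum_j\mathcal P_j=\mathcal P(\zeta)$. The Lipschitz bound for $p$ therefore gives the formula for $R_t$.

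To prove (c), we first note that
\[
\varphi^*(B/\zeta)=B/\zeta+J+Z,
\]
where $Z$ is holomorphic on $\overline\bbD$ with a zero of order at least $N/2$ at $0$. This is trivial in Types I and III. In Type II, let $\partial_0=w\,d/dw$, and let $F$ be the Laurent polynomial with $\partial_0F=B/\zeta$. Then $\varphi^*(B/\zeta)=\partial_0\sum_{j\geq0}(\partial_0^jF)H^j/j!$. The term $j=0$ is $B/\zeta$, the term $j=1$ is $J+O(w^{N-D})$, and the other terms are $O(w^{N-3D})$. Consequently,
\begin{equation}\label{yrec}
Y_t-Y_{t-1}=(\varphi^*X_{t-1}-X_{t-1})+Z-B\zeta+\varphi^*\mathcal E+(J-J_-)+\Pi.
\end{equation}
Every term on the right vanishes at $0$, and all but $\Pi$ are holomorphic on $\overline\bbD$.

The pockets from earlier steps lie in $|w|\leq e^{-1/(2N_{t-1})}$. The first three terms in (\ref{yrec}) vanish to order at least $N/2$ and are at most $C^tk$ on the circle. By the Schwarz lemma they are negligible on these pockets. The next two terms are negligible on all of $\overline\bbD$, and a direct estimate gives $\Pi=O(\ell^{-1})$ on these pockets. So the total change of $Y_t$ on a pocket after its creation is at most $1$.

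Finally, consider a new pocket, and let $x,R$ be the values at $w_j/|w_j|$. Since $p_j>0$, we have $a=R/x-1$ at that point, and $|x|\leq2k^3$. On the pocket, $|1-2\zeta|^m\leq(C\delta)^m\leq Ck^{-4}$. Hence
\[
X_t=R-(R-x)(1-2\zeta)^m+O(1)=R_{t-1}+O(1)
\]
there. On the boundary of the pocket, $|\Pi|\leq C$. Thus $|Y_t|\leq C$ on the boundary.
\end{proof}

We now show that the charge is almost entirely used up.

\begin{lemma}\label{spent}
For some outcome, $\int_0^{2\pi}|R_T(e^{i\theta})|\,d\theta\leq C$.
\end{lemma}

\begin{proof}
By Fubini's theorem it suffices to bound the expectation of $|R_T(w)|$ for a fixed $w$ on the circle. At each step, $\zeta$ is then uniformly distributed and independent of $x,R,a,b,p$. By Lemma \ref{step}(b), $|\operatorname{Im}R|\leq1$ and $r\geq1$ at all times, and $r$ is a supermartingale up to negligible errors.

Group the steps into \textit{rounds} of Types I, II, III. Call a round \textit{active} if $4\leq r\leq3k$ at its start and at the start of all earlier rounds. We will show that, with probability at least $1-C/k$, the active period ends with $r<4$ by time $T$. Optional stopping then gives $\mathbb E|R_T|\leq C$. Below, $\Delta$ denotes the increment over an active round, and the expectation of an increment is conditional on the past.

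\vspace{1mm}
\noindent\textit{Step 1: the active period is short.} The function $r(8k-r)$ is concave and increasing on $[0,4k]$. In every active round, $|b|\geq c\kappa$ in the step of Type II or in that of Type III. So $\mathbb E\Delta(r(8k-r))\leq-c\kappa^2$. From any active state, the expected number of remaining active rounds is thus at most $Ck^2/\kappa^2\leq Ck^{2+2\eta}$. Applying Markov's inequality to successive blocks of rounds, we see that the active period lasts until time $T$ with probability at most $1/k$.

\vspace{1mm}
\noindent\textit{Step 2: a supermartingale.} Put
\[
U=\log\max\left(|x-R|,\ \eps_0|R|/10\right),\qquad W=r+\kappa U.
\]
Then $U=\log(|x|+|R|)+O(1)$. Hence $|\Delta U|\leq C$ and $|\Delta W|\leq C\delta$. We claim that
\begin{equation}\label{super}
\mathbb E\Delta W\leq Ck^{-10}.
\end{equation}
Condition on $\vartheta$, and consider three cases.
\begin{itemize}
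\item If $\sigma\geq1$, then $p=1$ and $\mathbb E\Delta r=-\delta+O(k^{-50})$. This outweighs $\kappa\Delta U$ if $c_1$ is small.
\item The event $|\sigma|<1$ has probability $O(k^{-20})$.
\item If $\sigma\leq-1$, then the step of Type I changes nothing, apart from negligible errors, and $|x-R|\geq\frac12\eps_0\max(|x|,|R|)$. Thus $U=\log|x-R|$ throughout the round. Up to relative errors $O(k^{-10})$, the step of Type II replaces $x-R$ by $xe^{\eps\zeta}-R$, and the step of Type III replaces $x-R$ by $x-R-b\zeta$. Both are holomorphic and zero-free for $|\zeta|\leq1$, so $\mathbb E\Delta U=O(k^{-10})$.
\end{itemize}
This proves (\ref{super}).

Call an active round \textit{low} if $|x|\leq k^{12}$ at its start. In any other active round, $\Delta r=-\kappa\eps\Real\zeta+O(k^{-50})$ and $\Delta U=\eps\Real\zeta+O(k^{-9})$, where $\zeta$ is the variable of the step of Type II. So $\Delta W=O(k^{-9})$ in such a round.

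\vspace{1mm}
\noindent\textit{Step 3: few rounds are low.} Consider the subharmonic function
\[
\Theta(x)=\int_{\kappa/10}^{k^{13}}\log\max(|x|,y)\,\frac{dy}y.
\]
Up to the errors in Lemma \ref{step}(b), each step replaces $x$ by a holomorphic or antiholomorphic function of $\zeta$ with value $x$ at $\zeta=0$. So $\mathbb E\Delta\Theta\geq-k^{-9}$ in every round.

In a low round, $\mathbb E\Delta\Theta\geq c$. Indeed, as a function of $\log|x|$, $\Theta$ has second derivative $1$ for $\kappa/10<|x|<k^{13}$. If $|x|\geq\kappa/5$ before the step of Type II, that step gains $\eps^2/4+o(1)$ on average. Otherwise $|x|\leq\kappa/4$ before the step of Type III, and that step makes $|x|\geq0.7\kappa$.

On the other hand, $\Theta(x)-\Theta(k)\leq C\log k\,(W/\kappa+C)$. By (\ref{super}), the expectation of $W$ when the active period ends, or at time $T$ if that is earlier, is at most $2k$. So the expected number of low rounds is at most $Ck\log k/\kappa$.

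\vspace{1mm}
\noindent\textit{Step 4.} By Steps 2 and 3, the martingale part of $W$ over the active period has variance at most $C\delta^2k\log k/\kappa+1\leq Ck$. Initially $W\leq k+1$, while $r>3k$ implies $W\geq3k-1$. By (\ref{super}) and Doob's inequality, the active period ends with $r>3k$ with probability at most $C/k$. Together with Step 1, this completes the proof.
\end{proof}

\noindent\textit{Proof of Proposition \ref{bad}.}
Fix an outcome as in Lemma \ref{spent}, and drop the index $T$ from $\Psi,\Xi,X,Y,R$. Call a quantity \textit{moderate} if it is at most $N_T^C$. Since $\log N_T\leq Ck^{2+3\eta}\log k$, the number $N:=n+1$ exceeds every fixed power of $N_T$ when $k$ is large. Let $G=\Psi(\bbD)$, let $\phi$ be the conformal map of the exterior of $\overline G$ onto the exterior of $\overline\bbD$ with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$, and let $g=\log|\phi|$.

We first need a lower bound for $g$. By (\ref{small}), $\overline G\subseteq\Psi_{t-1}(\{|w|\leq e^{1/(10N_t)}\})$ for $1\leq t\leq T$. Let $g_t$ be the minimum of $g\circ\Psi_t$ on $|w|=e^{1/N_t}$. Then $g_0\geq1/2$, and the minimum principle gives
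\[
g(\Psi_{t-1}(w))\geq g_{t-1}N_{t-1}\left(\log|w|-\frac1{10N_t}\right),\qquad e^{1/(10N_t)}\leq|w|\leq e^{1/N_{t-1}}.
\]
Hence $g_t\geq g_{t-1}/(2\ell)$. It follows that
\[
2^{-T-1}\log|w|\leq g(\Psi(w))\leq C,\qquad1\leq|w|\leq e^{1/N_T},
\]
where the upper bound holds because $|\Psi|\leq e$ and $\cpct(\overline G)\geq1/4$. By reflection, $\phi$ continues analytically across $\partial G$. By Cauchy's estimates, there is $\tau>0$, with $1/\tau$ moderate, such that $\omega=\log\phi$ is a conformal coordinate modulo $2\pi i$ on a collar $|\Real\omega|\leq\tau$ of $\partial G$. On this collar $|dz/d\omega|^{\pm1}$ is moderate. We may assume that the collar is disjoint from the images of the pockets.

Approximate $\sqrt{1+|R|}+2$ on the circle to within $1/2$ by a real trigonometric polynomial of moderate degree. Write this as the real part of a polynomial that is real at $0$, and let $O(w)$ be the square of that polynomial. Then $\int|O(e^{i\theta})|\,d\theta\leq C$ by Lemma \ref{spent}. Put $w=\Psi^{-1}(z)$. After decreasing $\tau$, we have $|O(w)|\geq1$ on $G$ and on the collar, and $|R(w)|\leq C|O(w)|$ on the collar. Define
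\[
\mathcal U(z)=\frac{\Psi'(w)}{O(w)},\qquad\mathcal V(z)=\frac{Y(w)}{wO(w)}.
\]
By Lemma \ref{step}(c), the poles of $\mathcal V$ lie in the images of the pockets, and $|\mathcal V|\leq C$ on the boundaries of these images. Let $\mathcal V_0$ be the sum of the principal parts of $\mathcal V$. The functions $\mathcal U^{\pm1}$ and $\mathcal V-\mathcal V_0$ are holomorphic and moderate on the union of $G$ and the collar. The function $\Xi$ is moderate on the collar, and
\begin{equation}\label{jump}
\mathcal U\,\Xi-\mathcal V=\frac{R(w)}{wO(w)}=O(1)\qquad\mbox{there.}
\end{equation}

Let $Q_1$ and $Q_2$ be the polynomial parts of $\phi^N$ and $\phi^N\Xi$ at $\infty$. Apply Cauchy's formula on the curve $\Real\omega=-\tau$. It shows that, up to errors $O(e^{-N\tau/4})$, these polynomials equal $\phi^N$ and $\phi^N\Xi$ on $|\Real\omega|\leq\tau/2$, and vanish on the images of the pockets. Truncating Faber series, we find polynomials $S_1$ and $S_2$ of degree at most $N-2$ that approximate $\mathcal U$ and $\mathcal V-\mathcal V_0$ on $\overline G\cup\{g\leq\tau/2\}$, again with error $O(e^{-N\tau/4})$. Put
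\[
Q=Q_1-S_1,\qquad f_0=Q_2-S_2-\mathcal V_0.
\]
If $\gamma_0$ is the leading coefficient of $Q$, then $f_0=k\gamma_0z^n+O(z^{n-1})$ at $\infty$. Also $|f_0|\leq C$ on the boundaries of the images of the pockets.

On $|\Real\omega|\leq\tau/2$ we have $Q=e^{N\omega}-\mathcal U+O(e^{-N\tau/4})$. There $\log\mathcal U$ is single-valued, and it is moderate together with its derivative. By Rouch\'e's theorem, $Q$ has $N$ simple zeros $z_1,\ldots,z_N$, with $\omega(z_j)=2\pi ij/N+O(N_T^C/N)$. These are all of its zeros, and $|Q'(z_j)|=(1+o(1))N|\mathcal U\,\omega'|(z_j)$. Comparing with a Riemann sum, we get
\[
\sum_{j=1}^N\frac1{|Q'(z_j)|}\leq C\int_{\partial G}\frac{|dz|}{|\mathcal U|}=C\int_0^{2\pi}|O(e^{i\theta})|\,d\theta\leq C.
\]
By (\ref{jump}), $|f_0(z_j)|\leq C$ for every $j$.

Let $K$ consist of the images of the pockets, together with closed disks about the points $z_j$ that are so small that $|f_0|\leq C$ on them. For any monic polynomial $P$ of degree $n$, the residue theorem gives the classical identity $\sum_jP(z_j)/Q'(z_j)=1/\gamma_0$ (compare \cite{BERW}). Hence $|\gamma_0|t_n(K)\geq c$, and we can take $f=f_0/C$. The first step of the construction creates pockets, and their images contain disks of radius $1/n$. \hfill$\Box$

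\section{Consequences of the Construction}\label{conseq}

\noindent\textit{Proof of Theorem \ref{lower}.}
(a) Choose $\eta$ so that $1/(2+4\eta)>1/2-\eps$. Apply Proposition \ref{bad} with $k=\lfloor(\log n)^{1/(2+4\eta)}\rfloor$, and define $u$ from $f$ as in Section \ref{first}. For a regular value $t\in(0,1)$, the set $K'=\{u\leq t\}$ contains $K$. It is a finite union of disjoint closed Jordan regions with analytic boundaries, and its Green function is $(u-t)/n$. Hence $m_n(K')=\cpct(K')^n=e^t/|\gamma|$, while $t_n(K')\geq ck/|\gamma|$.

(b) We use the behavior of Chebyshev polynomials under polynomial preimages \cite{KB}. Let $S$ be a polynomial with leading term $az^d$, and let $P$ be monic of degree $nd$. The average of $P$ over the $d$ solutions of $S(z)=\zeta$ is a polynomial in $\zeta$ with leading term $a^{-n}\zeta^n$. So $t_{nd}(S^{-1}(K))\geq|a|^{-n}t_n(K)$. It follows that the inequality $|\gamma|t_n(K)\geq ck$ of Proposition \ref{bad} passes from the pair $(K,f)$ to the pair $(S^{-1}(K),f\circ S)$.

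We will construct regular compact sets $K^{(1)}\subseteq K^{(2)}\subseteq\cdots$ with connected complements, and bounded open sets $U_j\supseteq K^{(j)}$ with $\overline{U_{j+1}}\subseteq U_j$. We will also construct rational functions $f_j$ with finite poles in $K^{(j)}$ and leading terms $\gamma_jz^{n_j}$, where $n_j\to\infty$. We require that $|f_j|<1$ on $U_j\setminus K^{(j)}$, that the Green function of $K^{(j)}$ is at most $1/j$ on $U_j$, and that
\[
|\gamma_j|\,t_{n_j}(K^{(j)})\geq(\log n_j)^{1/2-1/j}.
\]

Proposition \ref{bad} provides the first stage. Given stage $j$, Hilbert's lemniscate theorem gives a polynomial $S_0$ with $|S_0|\leq1$ on $K^{(j)}$ and $|S_0|>2$ off $U_j$. Take $K^*$ and $f$ from Proposition \ref{bad}, with $\eta$ small, $n$ very large, and $k$ as in part (a). Let $\overline{B(z_0,1/n)}\subseteq K^*$. Put
\[
S=z_0+n^{-1}S_0^{\lceil\log_2(6n)\rceil},\qquad K^{(j+1)}=S^{-1}(K^*),\qquad f_{j+1}=f\circ S.
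\]
Then $K^{(j)}\subseteq K^{(j+1)}\subseteq U_j$, and $n_{j+1}=n\deg S\leq n^2$ if $n$ is large. A sufficiently small neighborhood $U_{j+1}$ of $K^{(j+1)}$ completes the step.

Let $K$ be the closure of $\bigcup_jK^{(j)}$. Then $K\subseteq U_j$ for every $j$. So the Green function of $K$ is at most $1/j$ near $K$ for every $j$, and $K$ is regular. Moreover, $m_{n_j}(K)\leq1/|\gamma_j|$ and $t_{n_j}(K)\geq t_{n_j}(K^{(j)})$. Thus the upper limit in (b) is at least $1/2$. By Theorem \ref{upper}, it equals $1/2$. \hfill$\Box$

\vspace{2mm}

\noindent\textit{Proof of Corollary \ref{conformal}.}
Composition with the conformal map shows that $m_n(K_1)=m_n(K_2)\leq t_n(K_2)$. The first claim now follows from Theorem \ref{upper}.

For the second claim, let $K_1$ be the set $K'$ from the proof of Theorem \ref{lower}(a). We use a standard gluing argument (compare \cite{EKS}). The function $F=e^{-t}f$ maps each boundary curve of $K_1$ onto the unit circle as a covering of some degree $d$. Attach a copy of $\bbD$ to $\Omega_1\cup\{\infty\}$ along this curve by means of a branch of $F^{1/d}$, and extend $F$ to the copy as $w^d$. The resulting surface is a sphere, and $F$ is meromorphic on it with a single pole. In a uniformizing coordinate of the form $z+O(1)$, the function $F$ is a polynomial of degree $n$, and $\Omega_1$ becomes the complement of the lemniscate $K_2=\{|F|\leq1\}$. Therefore $t_n(K_2)=m_n(K_2)=m_n(K_1)$. Since $t_n(K_1)\geq(\log n)^{1/2-\eps}m_n(K_1)$ and $\eps$ is arbitrary, the claim follows. \hfill$\Box$

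\end{document}
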